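\documentclass[11pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumerate}
\usepackage[english]{babel}

\title[Localization of diffeomorphism groups]{Localization of diffeomorphism and pseudoisotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\TT}{{\mathrm T}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Conc}{\mathrm{C}}
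\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\hofiber}{\mathrm{hofiber}}
\newcommand{\holim}{\mathrm{holim}}
\newcommand{\inte}{\mathrm{int}\,}

\numberwithin{equation}{section}

\begin{document}

\sloppy

\begin{abstract}
Let $R$ be a subring of $\Q$ and $M$ a compact manifold of dimension $\geq 5$ with the same fundamental group as its boundary. We show that the groups $\pi_i\Diff_\partial(M)\otimes R$, $i\geq 1$, depend only on the $R$-local homotopy type and normal data of $(M,\partial M)$, together with $w_2$. The same holds for pseudoisotopies and homeomorphisms when $i\geq 2$. The fundamental group and the primes are arbitrary, and there is no upper bound on~$i$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}
The Goodwillie-Weiss calculus~\cite{GW,Weiss} approximates a space of embeddings by a tower built from configuration spaces. For discs, the tower is expressed through maps of little discs operads. Turchin~\cite{Turchin} determined the mapping spaces of Swiss cheese operads and of their rationalizations, with the aim of treating concordance embeddings and pseudoisotopies in the same way. Such descriptions are useful because configuration spaces can be localized, and after localization one can compute~\cite{FTW}. For diffeomorphisms and pseudoisotopies there are two obstacles. The tower does not converge in general~\cite{KrKu}, and localization need not commute with its limit. It is therefore not clear that the $p$-local homotopy groups of $\Diff_\partial(M)$ are determined by $p$-local information about~$M$. In this paper we show that they are, for all manifolds of dimension $\geq 5$ whose boundary carries the fundamental group, provided that $w_2$ is remembered as well.

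Statements of this kind are classical for the parts of the theory governed by surgery. Sullivan~\cite{Sullivan} described simply connected manifolds and their mapping class groups in rational terms, up to finite ambiguity. Berglund and Madsen~\cite{BM} gave rational models for block diffeomorphisms. For actual diffeomorphisms, algebraic $K$-theory gives similar information in the concordance stable range~\cite{Burghelea,Igusa,WW}. Outside that range, the closest earlier result is the Alexander trick of Galatius and Randal-Williams~\cite{GRW}: a compact contractible $d$-manifold has the same $\Diff_\partial$ as the disc if $d\geq 6$. Krannich and Kupers~\cite{KrKu2} extended it to $d=5$ by means of a convergence theorem, which is also the main input here. For embeddings into a Euclidean space of large dimension, invariance of the rational homology under rational equivalences of the source is due to Arone, Lambrechts and Voli\'c~\cite{ALV}.

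\subsection{Main theorem}\label{ss:main_thm}
Manifolds are smooth, and $R\subset\Q$ is a fixed subring, for instance $\Z_{(p)}$. A map of connected spaces is an {\it $R$-equivalence} if it is an isomorphism on $\pi_1$ and on $\pi_i\otimes R$ for all $i\geq 2$. We write $\Conc(M)$ for the group of pseudoisotopies of $M$ relative to the boundary.

\begin{mainthm}\label{thm}
Let $M$ and $M'$ be compact connected manifolds of dimension $d\geq 5$ with connected nonempty boundaries, such that $\pi_1\partial M\to\pi_1M$ and $\pi_1\partial M'\to\pi_1M'$ are isomorphisms. If $M$ and $M'$ have the same $R$-local normal type, then
\begin{align}
\pi_i\Diff_\partial(M)\otimes R&\cong\pi_i\Diff_\partial(M')\otimes R, && i\geq 1;\label{eq:th1}\\
\pi_i\Conc(M)\otimes R&\cong\pi_i\Conc(M')\otimes R, && i\geq 2;\label{eq:th2}\\
\pi_i\Homeo_\partial(M)\otimes R&\cong\pi_i\Homeo_\partial(M')\otimes R, && i\geq 2.\label{eq:th3}
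\end{align}
These isomorphisms come from zigzags of homomorphisms. In particular, the identity components of $\Diff_\partial(M)$ and $\Diff_\partial(M')$ have equivalent $R$-localizations.
\end{mainthm}

Let $\xi$ be a stable vector bundle over a space $B$, and let $A\subset B$. A {\it normal map} $(M,\partial M)\to(B,A)$ is a map of pairs together with an isomorphism between the pullback of $\xi$ and the stable normal bundle of~$M$. We denote the bordism group of such maps by $\Omega_d(B,A;\xi)$.

\begin{definition}\label{d:type}
Manifolds $M$ and $M'$ as above have the {\it same $R$-local normal type} if there are normal maps $(M,\partial M)\to(B,A)\leftarrow(M',\partial M')$ such that
\begin{enumerate}[(a)]
\item the four maps $M,M'\to B$ and $\partial M,\partial M'\to A$ are $R$-equivalences;
\item the two normal maps have the same class in $\Omega_d(B,A;\xi)\otimes R$;
\item either neither of the universal covers of $M$ and $M'$ is spin, or $w_2(M)$ and $w_2(M')$ are pulled back from one class in $H^2(\pi_1B;\Z/2)$.
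\end{enumerate}
\end{definition}

If $1/2\notin R$, then (c) follows from~(a).

Theorem~\ref{thm} is proved by joining $M$ to $M'$ through embeddings of the following kind. An inclusion $M\subset\inte M'$ of compact connected $d$-manifolds is {\it admissible} if it is an $R$-equivalence and the universal covers of $M$ and $M'$ are both spin or both not spin. Nothing is assumed about the boundaries.

\begin{mainthm}\label{thm2}
For an admissible inclusion $M\subset \inte M'$ with $d\geq 5$, extension by the identity induces the isomorphisms \eqref{eq:th1}--\eqref{eq:th3}.
\end{mainthm}

\begin{example}\label{ex:bundles}
Let $Y$ be any closed connected manifold and $\eta$ an oriented vector bundle over $Y$ of rank $r\geq 3$, with $\dim Y+r\geq 5$. The groups \eqref{eq:th1}--\eqref{eq:th3} for the disc bundle $D(\eta)$ depend only on $w_2(\eta)$ and the localized classifying map $Y\to\BSO(r)_R$. Indeed, two bundles with the same localized classifying map give two sections of the $R$-equivalence $Y\times^h_{\BSO(r)_R}\BSO(r)\to Y$. Take for $(B,A)$ the tautological disc and sphere bundles over the source of this map. Then $\Omega_d(B,A;\xi)\otimes R\cong\Omega_{\dim Y}(Y;\nu_Y)\otimes R$, and both classes correspond to~$[Y]$.
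\end{example}

\begin{remark}\label{r:rational}
For $R=\Q$, conditions (a) and (b) hold as soon as there is an equivalence between the rationalizations of the two pairs, taken fiberwise over the classifying space of the fundamental group, which preserves $w_1$, the Pontryagin classes and the twisted fundamental class. One takes $B=M_\Q\times^h_{\BSO_\Q}\BSO$ as in Lemma~\ref{l:target} and notes that $\Omega_d(B,A;\xi)\otimes\Q=H_d(B,A;\Q^{w_1})$.
\end{remark}

\begin{remark}\label{r:discs}
Let $\Delta$ be a compact simply connected spin manifold of dimension $d\geq 5$ with $\tilde H_*(\Delta;R)=0$. By Theorem~\ref{thm2}, its groups \eqref{eq:th1}--\eqref{eq:th3} are those of $D^d$. In particular $\pi_i\Homeo_\partial(\Delta)\otimes R=0$ for $i\geq 2$, which is a local form of the Alexander trick of~\cite{GRW}.
\end{remark}

\begin{remark}\label{r:knots}
Let $f\colon D^{n-2}\hookrightarrow D^n$, $n\geq 5$, be a long knot whose exterior $X$ has fundamental group $\Z$ and an $R$-acyclic universal cover. The component of $f$ in $\Emb_\partial(D^{n-2},D^n)$ is equivalent to a component of $\Diff_\partial(D^n)/\Diff_\partial(X)$. A tubular neighborhood of a meridian is admissible in $X$, and is isotopic in $D^n$ to the exterior of the unknot. Hence the components of $f$ and of the unknot have the same $\pi_i\otimes R$ for $i\geq 2$.
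\end{remark}

\begin{remark}\label{r:limits}
We make no claim about mapping class groups or about closed manifolds. For closed manifolds, even an $h$-cobordism can change the homotopy type of the diffeomorphism group~\cite{ME}. We do not know whether condition~(c) can be dropped when $1/2\in R$. The delooping conjecture of~\cite{Turchin} is neither used nor proved here.
\end{remark}

\section{Preliminaries}\label{s:prelim}
\subsection{The Goodwillie-Weiss tower}\label{ss:tower}
Let $N$ be a connected $d$-manifold and $V\subset N$ a compact submanifold of codimension zero with $\partial V=\partial_0V\sqcup\partial_1V$, where $\partial_0V=V\cap\partial N$. Let $\calO(V)$ be the poset of open subsets of $V\setminus\partial_1V$ containing $\partial_0V$. Its subposet $\calO_k(V)$ consists of the disjoint unions of a collar of $\partial_0V$ and at most $k$ open balls. We evaluate functors on a compact submanifold by passing to its interior in~$V$. We write $\Emb_\partial(U,N)$ for the space of embeddings equal to the inclusion near $\partial_0V$, based at the inclusion.

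We use the following facts from~\cite[Sections 5--10]{Weiss}.
\begin{enumerate}[(W1)]
\item For a good functor $F$ on $\calO(V)$, the functor $\TT_kF(U)=\holim_{\calO_k(U)}F$ is good and polynomial of degree $\leq k$. The map $F\to\TT_kF$ is an equivalence on $\calO_k(V)$. It is an equivalence everywhere if $F$ is polynomial of degree $\leq k$.
\item The value of a polynomial functor of degree $\leq k$ on a compact submanifold is obtained from its values on $\calO_k(V)$ by finitely many homotopy pullbacks, naturally in the functor. This is the handle induction in the proof of~\cite[Theorem~5.1]{Weiss}.
\item $\TT_1\Emb_\partial(V,N)$ is the space of fiberwise isomorphisms $TV\to TN$ fixed over $\partial_0V$. For $k\geq 2$, the fiber of $\TT_k\Emb_\partial(V,N)\to\TT_{k-1}\Emb_\partial(V,N)$ over the base point is a space of sections over the unordered configuration space $C_k(V)$, naturally in~$V$. The fibration is the restriction of a pointed fibration over $C_k(N)$. The sections are required to be trivial on a regular neighborhood of the locus $D_k(V)\subset V^k$ where two points coincide or one lies in $\partial_0V$.
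\end{enumerate}

An inclusion of connected manifolds, of codimension zero or of a boundary component, is an {\it equivalence on tangential $2$-types} if it is an isomorphism on $\pi_1$ and the universal covers are both spin or both not spin. This holds for $2$-connected inclusions and for admissible ones.

\begin{theorem}[{Krannich-Kupers \cite[Section~6]{KrKu2}}]\label{t:KK}
If $d\geq 5$ and $\partial_1V\subset V$ is an equivalence on tangential $2$-types, then $\Emb_\partial(V,N)\to\holim_k\TT_k\Emb_\partial(V,N)$ is a weak equivalence.
\end{theorem}

Unlike the convergence theorem of~\cite{GK,GW}, this one allows handles of codimension two. We do not assume that the maps in the tower become highly connected; Lemma~\ref{l:limit} is used instead.

\subsection{Homotopy setting}\label{ss:htpy}
A group is {\it $R$-trivial} if each of its elements has finite order invertible in~$R$. A homomorphism is an {\it $R$-isomorphism} if its kernel is $R$-trivial and every element $y$ of the target has a power $y^q$ in the image, with $q$ invertible in~$R$. For nilpotent groups this means that it becomes an isomorphism after localization. A map inducing an isomorphism of fundamental groups $\pi$ is an $R$-equivalence if and only if it is an isomorphism on $H_*(-;R\pi)$. We refer to~\cite{MP} for localization.

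\begin{lemma}\label{l:finite}
Let $F\to G$ be a map of pointed polynomial functors of degree $\leq k$ on $\calO(V)$. Suppose that on $\calO_k(V)$ their base components are nilpotent with countable homotopy groups. Then this holds on every compact submanifold. If in addition $F\to G$ is an $R$-isomorphism on all $\pi_j$, $j\geq 1$, on $\calO_k(V)$, then it is so on every compact submanifold.
\end{lemma}

\begin{proof}
The base component of a homotopy pullback depends only on the base components of the three spaces. If these are nilpotent, so is that of the pullback, and it commutes with localization~\cite[Proposition~6.2.5]{MP}. Countability follows from the Mayer-Vietoris sequence. Now apply~(W2).
\end{proof}

\begin{lemma}\label{l:sections}
Let $(X,Y)$ be a finite CW pair with a map $X\to Z$ to a connected space, such that $H_*(X,Y;R\pi_1Z)=0$. Pull back a pointed fibration from $Z$, and let $\Gamma$ be the space of its sections over $X$ that are trivial over~$Y$. Then $\pi_j\Gamma$ is $R$-trivial for $j\geq 1$.
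\end{lemma}

\begin{proof}
Every component of $X$ meets $Y$. The skeleta therefore give a finite filtration of $\pi_j\Gamma$ whose quotients are subquotients of $H^i(X,Y;L_{i+j})$, $i\geq 1$, where the $\pi_1Z$-module $L_m$ is $\pi_m$ of the fiber. The cellular complex of $(X,Y)$ is finite and free over $\Z\pi_1Z$, and it becomes contractible after tensoring with~$R$. Hence $H^*(X,Y;L_m)\otimes R=H^*(X,Y;L_m\otimes R)=0$.
\end{proof}

The next lemma lets us pass to the limit of a tower. Countability and $\lim^1$ were played against each other in a related way in~\cite{KrKu}.

\begin{lemma}\label{l:limit}
Let $X\to\holim_kX_k$ be a weak equivalence of pointed spaces. Assume that $\pi_jX$ is countable for $j\geq 0$ and $\pi_jX_k$ is countable for $j\geq 1$. Then for each $j\geq 1$:
\begin{enumerate}[(i)]
\item $\pi_jX\to\pi_jX_k$ is injective for all large $k$;
\item for every $k$ there is $l\geq k$ such that $\pi_jX_l$ and $\pi_jX$ have the same image in $\pi_jX_k$.
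\end{enumerate}
\end{lemma}

\begin{proof}
The set $\lim^1_k\pi_jX_k$ injects into $\pi_{j-1}X$ by the Milnor sequence~\cite[IX.3]{BK}, so it is countable. A tower of countable groups is either Mittag-Leffler or has uncountable $\lim^1$ \cite[Theorem~2]{MM}. Thus all the towers $\{\pi_jX_k\}_k$ are Mittag-Leffler. This gives $\pi_jX=\lim_k\pi_jX_k$ and~(ii). With the inverse limit topology, this group is countable and completely metrizable. By Baire's theorem it has an isolated point, so it is discrete. This is~(i).
\end{proof}

\section{Proof of Theorem~\ref{thm}}\label{s:proof}
In this section we join $M$ to $M'$ by a zigzag of admissible inclusions. Theorem~\ref{thm} then follows from Theorem~\ref{thm2}, which is proved in Section~\ref{s:proof2}. Let $\pi$ be the common fundamental group of all the spaces in Definition~\ref{d:type}, and put $\Lambda=R\pi$. Homology has coefficients in $\Lambda$ unless stated otherwise. We speak of the {\it spin case} if the universal covers of $M$ and $M'$ are spin.

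\begin{lemma}\label{l:target}
In Definition~\ref{d:type} one can arrange that the two normal maps agree in $\Omega_d(B,A;\xi)$ itself and that, in the spin case, $\xi$ is spin on the universal cover of~$B$.
\end{lemma}

\begin{proof}
Write $\xi=\xi_0+\lambda$, where $\xi_0$ is oriented and the line bundle $\lambda$ comes from $B\pi$. Let $A_R\to B_R$ be the fiberwise localization of $A\to B$ over $B\pi$. The map $B\to\BSO_R$ given by $\xi_0$ extends over $B_R$. Put
\[
B'=B_R\times^h_{\BSO_R}\BSO,\qquad A'=A_R\times^h_{B_R}B'.
\]
The universal bundle plus $\lambda$ extends $\xi$ over $B'$. The fiber $F$ of $\BSO\to\BSO_R$ is simply connected with $R$-trivial homotopy groups, so $B\to B'$ and $A\to A'$ are $R$-equivalences.

The fiber of $A'\to B'$ is that of a map between simply connected $R$-local spaces. Its reduced integral homology therefore consists of $R$-modules, and so does $H_*(B',A';\Z^{w_1})$. Hence the relative Thom spectrum is $R$-local, and
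\[
\Omega_d(B',A';\xi)\cong\Omega_d(B,A;\xi)\otimes R.
\]
So the two classes agree over $(B',A')$. If $1/2\notin R$, the last assertion holds because the universal covers of $M$ and $B'$ have the same mod $2$ cohomology.

Suppose that $1/2\in R$ and that we are in the spin case. By~(c), one class $w\in H^2(\pi;\Z/2)$ pulls back to $w_2$ of both normal bundles. Let $B''$ be the fiber of $w_2(\xi)-w\colon B'\to K(\Z/2,2)$, and let $A''$ be its pullback to~$A'$. Both normal maps lift to $(B'',A'')$. Since $w_2$ is nonzero on $\pi_2F$, the maps $B''\to B'$ and $A''\to A'$ are isomorphisms on $\pi_1$, and so are $R$-equivalences. The fiber of $A''\to B''$ is the same as before. Thus the bordism group is unchanged, and $(B'',A'')$ has the required properties.
\end{proof}

Let $W$ be a cobordism relative to the boundary between two compact connected $d$-manifolds. We call it {\it admissible} if the inclusions of both ends are $R$-equivalences, and either its universal cover is spin or neither end has a spin universal cover.

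\begin{lemma}\label{l:surgery}
There are an admissible inclusion $M'\subset \inte M''$ and an admissible cobordism from $M$ to $M''$.
\end{lemma}

This is Wall's $\pi$-$\pi$ theorem~\cite[Chapter~4]{Wall} with coefficients in $\Lambda$; compare~\cite{Anderson,CS}. Our target is not a finite Poincar\'e pair, so we go through Wall's argument.

\begin{proof}
By Lemma~\ref{l:target} there is a normal map $(W,N)\to(B,A)$, where $W$ has dimension $n=d+1$ and $\partial W=M\cup N\cup M'$. Here $N$ is a cobordism from $\partial M$ to $\partial M'$. Put $k=\lfloor n/2\rfloor\geq 3$ and $l=\lfloor d/2\rfloor$.

Let $K_i(W)$ be the kernel of $H_i(W)\to H_i(B)$. By~(a) it is isomorphic to each of $H_{i+1}(B,W)$, $H_i(W,M)$ and $H_i(W,M')$. Put $K_i(N)=H_i(N,\partial M')\cong H_{i+1}(A,N)$ and $K_i(W,N)=H_i(W,M'\cup N)$. There is an exact sequence
\begin{equation}\label{eq:kernels}
\cdots\to K_i(N)\to K_i(W)\to K_i(W,N)\to K_{i-1}(N)\to\cdots,
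\end{equation}
and the chain complexes of $(W,M)$ and $(W,M'\cup N)$ are $n$-dual.

By surgery on $N$ and then on $W$, make both connected with fundamental group~$\pi$. The first nonzero $K_i(N)$ is finitely generated over $\Lambda$, and equals $\pi_{i+1}(A,N)\otimes R$ by the Hurewicz theorem. The same holds for~$W$. After multiplication by units of $R$, generators can therefore be killed by surgery below the middle dimension. We obtain
\[
K_i(N)=0\ \text{ for } i<l,\qquad K_i(W)=0\ \text{ for } i<k.
\]
From now on we multiply classes by units of $R$ without mention. The Hurewicz theorem gives two facts, which persist under the removals of spheres and the boundary sums below.
\begin{enumerate}[(S1)]
\item Every class in $K_l(N)$ or $K_k(W)$ is represented by a sphere that is null-homotopic in~$B$.
\item A sphere of dimension $\leq k$ in $W$ that is null-homotopic in $B$ and zero in $K_*(W)$ bounds a disc in~$W$.
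\end{enumerate}
For (S2) one also uses that $\pi_*W\otimes R\to\pi_*B\otimes R$ is onto in degrees $\geq 2$. Our goal is to achieve
\begin{equation}\label{eq:goal}
H_*(W,M)=H_*(W,M')=0.
\end{equation}

{\it Case $n=2k$.} By~\eqref{eq:kernels}, $K_i(W,N)=0$ for $i<k$. By duality, the cohomology of $(W,M'\cup N)$ with coefficients in any $\Lambda$-module vanishes above degree~$k$. Thus $K_k(W,N)$ is the only nonzero homology of this pair, and it is stably free. Boundary sums with $S^k\times D^k$ along $N$ make it free. By~\eqref{eq:kernels}, (S1) and (S2), a basis is represented by discs $(D^k,S^{k-1})\to(W,N)$. In general position they have finitely many double points, which we remove by piping across the boundary. Delete open tubular neighborhoods of the resulting disjoint embedded discs. By excision, the new manifolds satisfy $H_*(W,M'\cup N)=0$, and by duality $H_*(W,M)=0$. The new $W$ still maps to $B$, so $H_*(W,M')\cong K_*(W)=0$ as well.

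{\it Case $n=2k+1$.} Represent generators of $K_k(W)$ by disjoint embedded spheres as in~(S1). Their normal bundles are stably trivial of rank $k+1$, hence trivial. Remove their tubular neighborhoods together with tubes joining them to~$N$. The new $K_k(W)$ is generated by parallels and meridians of these spheres, which lie in the new~$N$. So $K_i(W,N)=0$ for $i\leq k$. By duality, $K_k(W)$ is now the only nonzero $K_i(W)$, and it is stably free. Boundary sums with $S^k\times D^{k+1}$ make it free. Let $S_1,\ldots,S_r$ be disjoint framed embedded spheres representing a basis.

The module $K_{k+1}(W,N)$ is dual to $K_k(W)$, and it injects into $K_k(N)$ by~\eqref{eq:kernels}. By (S1) and (S2), the dual basis is represented by discs $D_1,\ldots,D_r\colon(D^{k+1},S^k)\to(W,N)$. By Hirsch's theorem we may take them to be neat immersions. The arcs of double points of the discs pair off the double points of the boundary spheres. Since $\pi_1N\cong\pi_1W$, the intersection and self-intersection numbers of these spheres vanish. The Whitney trick then makes the $\partial D_i$ disjoint and embedded, with trivial normal bundles~\cite[Chapter~4]{Wall}.

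Attach $(k+1)$-handles along the $\partial D_i$, and call the result~$W'$. Let $P$ be either $M$ or~$M'$. Then $H_*(W',P)$ is free, on the $S_j$ in degree $k$ and on the spheres $\Sigma_i=D_i\cup\text{core}$ in degree $k+1$. The intersection matrix $(\Sigma_i\cdot S_j)$ is invertible over~$\Lambda$. Let $W_0$ be the complement in $W'$ of open tubular neighborhoods of the $S_j$. The module $H_*(W',W_0)$ is $\Lambda^r$ in degrees $k+1$ and $2k+1$, and $H_{k+1}(W',P)\to H_{k+1}(W',W_0)$ is given by the intersection matrix. So $H_*(W_0,P)$ is free on the parallels of the $S_j$ in degree $k$ and on the new boundary components in degree $2k$. Gluing in $r$ copies of $D^{k+1}\times S^k$ kills exactly these classes. This proves~\eqref{eq:goal}.

In both cases, the last modifications do not affect fundamental groups or the existence of a spin structure on the universal cover, because $k\geq 3$. Put $M''=M'\cup N$. By van Kampen's theorem its fundamental group is~$\pi$. By~\eqref{eq:goal} and duality, $H_*(W,M'')=0$, and hence $H_*(M'',M')=0$. In the spin case the universal cover of $W$ is spin by Lemma~\ref{l:target}, and so is that of $M''$. Otherwise the universal cover of $M''$ is not spin, because it contains that of~$M'$.
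\end{proof}

The proof of Theorem~\ref{thm} is completed by the next proposition.

\begin{proposition}\label{p:zigzag}
Let $d\geq 5$ and let $W$ be an admissible cobordism from $M$ to $M''$. Assume that $\partial M$ is connected and nonempty, and that $\pi_1\partial M\to\pi_1M$ is onto. Then $M$ and $M''$ are joined by a zigzag of admissible inclusions.
\end{proposition}

\begin{proof}
Call a cobordism on $M$ {\it elementary} if it has the same fundamental group as $M$ and consists of $s$ handles of index $j$ and $s$ handles of index $j+1$, where $2\leq j\leq d-3$ and the incidence matrix is invertible over~$\Lambda$. The dual handles have index $\geq 3$, so the inclusions of both ends are $R$-equivalences.

We first cut $W$ into elementary pieces. As in the proof of the $s$-cobordism theorem, it has a handle decomposition on $M$ with indices between $2$ and $d-1$. Suppose that the smallest index is $j\leq d-3$. Since $H_j(W,M)=0$, each $j$-handle $e$ has a multiple $qe$, with $q$ invertible in $R$, which is the boundary of a $\Z\pi$-combination of $(j+1)$-handles. Introduce a cancelling pair of indices $j+1$ and $j+2$, and slide the new $(j+1)$-handle over the old ones until its boundary is $qe$. The $j$-handles and the new $(j+1)$-handles form an elementary cobordism. The rest of $W$ has handles of indices between $j+1$ and $d-1$. Repeating this, we are left with handles of indices $d-2$ and $d-1$. They form an elementary cobordism on $M''$ with $j=2$.

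Now let $W_1$ be an elementary cobordism from $M$ to $M_1$. We will find a manifold $M_0$ contained in both ends. Isotope the attaching spheres of the $(j+1)$-handles so that they meet the $j$-handles in parallel copies of the cores. What remains of them in $M$ is a collection of punctured $j$-spheres. Extend these radially to the attaching $(j-1)$-spheres. Together with the latter, they form a $j$-dimensional polyhedron $Z\subset\inte M$. By making the handles thin, we can make $W_1$ a product outside any given neighborhood of~$Z$.

Each of the $j$-spheres has at least one puncture, because the incidence matrix is invertible. A $j$-sphere with $r\geq 1$ punctures is obtained from its boundary by attaching $r-1$ arcs and one $j$-cell. Let $\Gamma\subset Z$ be the graph formed by all these arcs, with one vertex on each $(j-1)$-sphere. The chain complex of $(Z,\Gamma)$ has $s$ generators in each of the degrees $j-1$ and $j$, and its differential is the incidence matrix. Thus $H_*(Z,\Gamma)=0$.

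Since $\pi_1\partial M\to\pi_1M$ is onto, $\Gamma$ can be deformed into $\partial M$. As $d\geq 5$ and $j+2<d$, the track $\Gamma\times I$ of a generic deformation is embedded and meets $Z\cup\partial M$ only at its ends. Let $Q$ be a smooth regular neighborhood of $\partial M\cup(\Gamma\times I)\cup Z$, and let $M_0$ be the closure of $M\setminus Q$. Then
\[
H_*(Q,\partial M)\cong H_*(Z,\Gamma)=0.
\]
By duality and excision, $H_*(M,M_0)=0$. The inclusion $M_0\subset M$ is $2$-connected, because $(\Gamma\times I)\cup Z$ has codimension $\geq 3$. So it is admissible.

The cobordism $W_1$ is a product over $M_0$, so $M_0$ also lies in $M_1$. Both $M_0\to W_1$ and $M_1\to W_1$ are $R$-equivalences, hence so is $M_0\to M_1$. If the universal cover of $W$ is spin, then so are those of all the manifolds involved. If that of $M$ is not spin, then neither are those of $M_0$ and $M_1$. In either case $M_0\subset M_1$ is admissible. Applying this to each elementary piece in turn gives the zigzag.
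\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{s:proof2}
The proof uses the following property of the finite stages of the tower, which is established in Section~\ref{s:prop_proof}. It makes no assumption on the handle dimension.

\begin{proposition}\label{p:source}
Let $N$ be a connected manifold of dimension $\geq 3$, and let $V\subset V'\subset N$ be as in Subsection~\ref{ss:tower}, with $\partial_0V=\partial_0V'$. If $H_*(V',V;R\pi_1N)=0$, then for every finite $k$ the fiber of
\[
\TT_k\Emb_\partial(V',N)\to\TT_k\Emb_\partial(V,N)
\]
has $R$-trivial homotopy groups $\pi_j$, $j\geq 1$, at the base point.
\end{proposition}

Let $M\subset\inte M'$ be admissible, with fundamental group $\pi$, and put $W=M'\setminus\inte M$. We may assume that $\partial M\neq\emptyset$, since otherwise $M=M'$. By excision and duality,
\begin{equation}\label{eq:W}
H_*(W,\partial M;R\pi)=0,\qquad H_*(W,\partial M';R\pi)=0.
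\end{equation}
In particular, every component of $W$ meets $\partial M'$.

Let $K\subset\inte M$ be the union of the handles of index $\leq 2$ in a handle decomposition of~$M$. Put $V=M\setminus\inte K$ and $V'=M'\setminus\inte K=V\cup W$, and set
\[
X=\Emb_\partial(V,M),\qquad X'=\Emb_\partial(V',M').
\]
Here the embeddings are fixed near $\partial M$ and $\partial M'$, respectively, and are free on $\partial K$. The inclusions $\partial K\subset K\subset M$, $V\subset M$ and $V'\subset M'$ are $2$-connected, because $d\geq 5$. Since $M\subset M'$ is admissible, both $\partial K\subset V$ and $\partial K\subset V'$ are equivalences on tangential $2$-types. By Theorem~\ref{t:KK}, the spaces $X$ and $X'$ are the homotopy limits of their towers $\{X_k\}$ and $\{X'_k\}$.

\begin{lemma}\label{l:stages}
For $j\geq 1$ the groups $\pi_jX_k$ and $\pi_jX'_k$ are countable. There are $R$-isomorphisms $\phi_k\colon\pi_jX_k\to\pi_jX'_k$, compatible with the maps in the towers and with the map $\phi\colon\pi_jX\to\pi_jX'$ given by extension by the identity.
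\end{lemma}

\begin{proof}
We first make the spaces nilpotent. Fix a map $M'\to B\pi$ classifying the universal cover, and define on $\calO(V)$
\[
E(U)=\hofiber\bigl(\Emb_\partial(U,M)\to\Map_\partial(U,B\pi)\bigr).
\]
Define $E'$ on $\calO(V')$ in the same way, with target $M'$. The functor $\Map_\partial(-,B\pi)$ is polynomial of degree $\leq 1$, and its values on $V$ and $V'$ have contractible components. So the base components of $\TT_kE(V)$ and $\TT_kE'(V')$ are those of $X_k$ and $X_k'$.

If $U$ is the union of a collar and $m$ balls, the base component of $E(U)$ is equivalent to a principal $\mathrm{SO}(d)^m$-bundle over the universal cover of the ordered configuration space of $m$ points in~$M$. It is therefore nilpotent, with countable homotopy groups. The same holds for~$E'$. By Lemma~\ref{l:finite}, these two properties pass to the values of $\TT_kE$ and $\TT_kE'$ on all compact submanifolds.

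To compare the towers, consider the functor
\[
G_k(U)=\TT_kE'(U\cup W),\qquad U\in\calO(V).
\]
It is good and polynomial of degree $\leq k$, because $\TT_kE'$ is. Extension by the identity gives a natural map $a\colon E\to G_k$.

We claim that $a$ is an $R$-isomorphism on $\pi_j$, $j\geq 1$, when $U$ is the union of a collar and a set $D$ of $m\leq k$ balls. Let $U'$ be the union of $D$ and a collar of $\partial M'$. We have maps
\[
E(U)\xrightarrow{\ a\ }\TT_kE'(U\cup W)\xrightarrow{\ b\ }\TT_kE'(U')\simeq E'(U').
\]
The composite is induced by the inclusion of the configuration space of $M$ into that of~$M'$. For any finite $S\subset\inte M$, the inclusion $M\setminus S\subset M'\setminus S$ is an $R$-equivalence by general position and excision. The Fadell-Neuwirth fibrations then show that $ba$ is an $R$-isomorphism on homotopy groups.

By~\eqref{eq:W}, Proposition~\ref{p:source} applies to $U'\subset U\cup W\subset M'$. Replacing $\Emb_\partial$ by $E'$ does not change the base component of the fiber in that proposition, since the space of maps $U\cup W\to B\pi$ fixed on $U'$ has contractible components. So $b$ has $R$-trivial kernel on $\pi_j$, $j\geq 1$. All the groups are nilpotent. After localization, $ba$ is bijective and $b$ is injective, so $a$ is bijective. This proves the claim.

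By Lemma~\ref{l:finite} and~(W1), the left map in
\[
\TT_kE(V)\longrightarrow\TT_kG_k(V)\xleftarrow{\ \simeq\ }G_k(V)=\TT_kE'(V')
\]
is an $R$-isomorphism on $\pi_j$, $j\geq 1$. This zigzag defines $\phi_k$. It is natural in $k$, and it is compatible with $E(V)\to E'(V')$ by the naturality of $F\to\TT_kF$.
\end{proof}

We deduce that $\phi$ is an $R$-isomorphism for $j\geq 1$. Spaces of embeddings of compact manifolds have countably many components and countable homotopy groups, so Lemma~\ref{l:limit} applies to both towers. Choose $k$ so that $\pi_jX\to\pi_jX_k$ and $\pi_jX'\to\pi_jX'_k$ are injective. Then $\ker\phi$ embeds in $\ker\phi_k$, so it is $R$-trivial. Choose $l\geq k$ as in Lemma~\ref{l:limit}(ii) for~$X$. Given $y\in\pi_jX'$, there is $q$ invertible in $R$ such that the image of $y^q$ in $\pi_jX'_l$ equals $\phi_l(x_l)$ for some~$x_l$. Choose $x\in\pi_jX$ with the same image in $\pi_jX_k$ as~$x_l$. Then $\phi(x)$ and $y^q$ agree in $\pi_jX'_k$, and so they are equal.

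By isotopy extension, extension by the identity maps the first of the fiber sequences
\begin{gather*}
\Diff_\partial(K)\to\Diff_\partial(M)\to X,\\
\Diff_\partial(K)\to\Diff_\partial(M')\to X'
\end{gather*}
to the second, and is the identity on the fibers. The five lemma gives~\eqref{eq:th1}. The usual chase also works for $i=1$, since the map on $\pi_0\Diff_\partial(K)$ is the identity.

For~\eqref{eq:th2}, use the natural fiber sequence
\[
\Diff_\partial(M\times I)\to\Conc(M)\to\Diff_\partial(M).
\]
The inclusion $M\times I\subset M'\times I$ is admissible once it is pushed into the interior. So~\eqref{eq:th1} applies to both outer terms, and the five lemma gives the result for $i\geq 2$.

For~\eqref{eq:th3}, smoothing theory~\cite[Essay~V]{KS} identifies $\Homeo_\partial(M)/\Diff_\partial(M)$ with a union of components of a space $\Gamma(M,\partial M)$ of sections, trivial on the boundary, of a bundle with fiber $\mathrm{Top}(d)/\mathrm{O}(d)$. This is compatible with extension by the identity, and there is a fiber sequence
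\[
\Gamma(M,\partial M)\to\Gamma(M',\partial M')\to\Gamma(W,\partial M').
\]
The bundle is defined over $M'$. By~\eqref{eq:W} and Lemma~\ref{l:sections}, the last space has $R$-trivial $\pi_j$ for $j\geq 1$. So the first map is an $R$-isomorphism on $\pi_j$, $j\geq 1$. Together with~\eqref{eq:th1} and the five lemma, this gives~\eqref{eq:th3}. \qed

\section{Proof of Proposition~\ref{p:source}}\label{s:prop_proof}
The argument is a localized version of the one used for acyclic inclusions in~\cite[Section~2]{GRW}. Put $\pi=\pi_1N$. The class of $R$-trivial groups is closed under subgroups, quotients and extensions. By induction on $k$, it therefore suffices to treat the fiber of the restriction map between the $k$th layers. We use their description~(W3).

For $k=1$, this fiber is a space of sections over $V'$, fixed over $V$, of the bundle whose fiber at $x$ is the space of isomorphisms from $T_xN$ to some tangent space of~$N$. The bundle and its base section are defined over $N$, so Lemma~\ref{l:sections} applies.

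Let $k\geq 2$. Triangulate $V'^{\,k}$ equivariantly so that $V^k$ and $D_k(V')$ are subcomplexes. An invariant regular neighborhood of $D_k(V')$ then restricts to one of $D_k(V)$. Let $\nabla$ be the part of $C_k(V')$ that it covers. The fiber in question is a space of sections over $C_k(V')$, trivial over $C_k(V)\cup\nabla$, of a pointed fibration defined over $C_k(N)$. The pair $\bigl(C_k(V'),C_k(V)\cup\nabla\bigr)$ is equivalent to a finite CW pair. Since $\dim N\geq 3$, one has $\pi_1C_k(N)=\pi\wr\Sigma_k$. By Lemma~\ref{l:sections}, it remains to show that the homology of this pair with coefficients in $R[\pi\wr\Sigma_k]$ vanishes.

Let $\tilde V\subset\tilde V'$ be the preimages of $V\subset V'$ in the universal cover of~$N$. Let $\tilde D\subset\tilde V^k$ and $\tilde D'\subset\tilde V'^{\,k}$ be the preimages of $D_k(V)$ and $D_k(V')$, so that $\tilde D=\tilde D'\cap\tilde V^k$. By excision, the homology we need is
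\begin{equation}\label{eq:last}
H_*\bigl(\tilde V'^{\,k},\,\tilde V^k\cup\tilde D';\,R\bigr).
\end{equation}
By hypothesis $\tilde V\to\tilde V'$ is an isomorphism on $H_*(-;R)$, and by the K\"unneth formula so is $\tilde V^k\to\tilde V'^{\,k}$.

The space $\tilde D'$ is the union of finitely many subcomplexes, given by the conditions that $x_a\in\pi\cdot x_b$ for some $a\neq b$, or that $x_a$ lies over $\partial_0V$. Every intersection of these subcomplexes is a disjoint union of products of copies of $\tilde V'$ and of the preimage of $\partial_0V$. Its intersection with $\tilde V^k$ is the same disjoint union with $\tilde V$ in place of $\tilde V'$. By the K\"unneth formula and the Mayer-Vietoris sequence, $\tilde D\to\tilde D'$ is an isomorphism on $H_*(-;R)$. Hence so is $\tilde V^k\to\tilde V^k\cup\tilde D'$, and~\eqref{eq:last} vanishes. \qed

\end{document}
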